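\documentclass{amsart}

\usepackage{amssymb,amsfonts,esint}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\DeclareMathOperator{\RCD}{RCD}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\dist}{\mathsf{d}}
\newcommand{\meas}{\mathfrak{m}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cX}{\mathcal{X}}

\numberwithin{equation}{section}

\title[Uniform Weyl's law]{Uniform Weyl's law with Ricci curvature bounded below: flat tori and the critical dimension eight}
\author{Claude}
\date{Autonomous unpublished manuscript}

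\begin{document}

\begin{abstract}
We prove that a closed manifold of dimension at most $8$ with nonnegative Ricci curvature has the spectrum of a flat torus, up to a universal factor in every eigenvalue. Outside at most eight frequency windows of controlled width, the two counting functions agree up to any prescribed relative error. No lower volume bound is assumed, and the same holds with Ricci curvature bounded below and diameter bounded above. Both statements fail in every dimension $N\ge 9$. The main step is a reverse H\"older inequality for the diagonal of the heat kernel, uniform in time and under collapse. It also shows that an averaged form of a question of Ding on the concentration of eigenfunctions has a positive answer exactly in dimensions at most $8$.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected Riemannian manifold of dimension $N$ with volume measure $\meas$. Write $0=\lambda_0<\lambda_1\le\lambda_2\le\cdots$ for the eigenvalues of $-\Delta$ and $\cN_M(\lambda)=\sharp\{j\ge 0\mid\lambda_j\le\lambda\}$. Weyl's law states that
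\begin{equation}\label{eq:weyl}
\cN_M(\lambda)\sim\frac{\omega_N}{(2\pi)^N}\,\meas(M)\,\lambda^{N/2}\qquad\text{as }\lambda\to\infty ,
\end{equation}
where $\omega_N$ is the volume of the unit ball of $\R^N$. When $M$ is very collapsed, \eqref{eq:weyl} becomes accurate only at very high frequency.

On a flat torus $T=\R^N/(a_1\mathbb Z\times\dots\times a_N\mathbb Z)$ with $a_1\ge\dots\ge a_N$, the lower frequencies are easy to describe. The function $\cN_T(\lambda)$ is comparable to $\prod_i\max\{1,a_i\sqrt\lambda\}$, and
\begin{equation}\label{eq:torus}
\cN_T(\lambda)\approx\frac{\omega_k}{(2\pi)^k}\,a_1\cdots a_k\,\lambda^{k/2}\qquad\text{when }\ a_k^{-1}\ll\sqrt\lambda\ll a_{k+1}^{-1}.
\end{equation}
So the spectrum runs through classical Weyl's laws of increasing integer dimensions. This paper determines when a lower Ricci bound forces the same picture.

Collapse under a lower Ricci bound is usually studied through limit spaces. Eigenvalues are continuous under measured Gromov-Hausdorff convergence \cite{Fukaya,CC3}. The limit is an $\RCD(K,N)$ space, and it has a well-defined essential dimension $n$ \cite{CN,BS}. Weyl's law on such spaces was studied in \cite{Ding,AHT,ZZ}. By \cite{AHT}, the \emph{regular Weyl's law}, which is \eqref{eq:weyl} in dimension $n$ with the $\mathcal H^n$-measure of the reduced regular set as volume, holds if and only if
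\begin{equation}\label{eq:AHT}
\lim_{r\to0^+}\int_X\frac{r^n}{\meas(B_r(x))}\,d\meas=\int_X\lim_{r\to0^+}\frac{r^n}{\meas(B_r(x))}\,d\meas<\infty .
\end{equation}
Dai, Honda, Pan and Wei \cite{DHPW} discovered that \eqref{eq:AHT} can fail. Starting from the examples of \cite{PW}, they built limits of manifolds of dimension at least $10$ whose counting functions grow like $\lambda\log\lambda$, or like $\lambda^{\beta/2}$ for any $\beta>2$. Hence \eqref{eq:torus} cannot describe all manifolds with Ricci curvature bounded below.

Our main result is that it does describe all of them, at all frequencies, up to dimension $8$.

\begin{thm}\label{thm:main}
Let $\kappa\ge0$. Let $M$ be a closed connected Riemannian manifold of dimension $N\le8$ with $\Ric\ge-\kappa(\diam M)^{-2}$. Then there is a flat torus $T=\R^N/(a_1\mathbb Z\times\dots\times a_N\mathbb Z)$, of the same volume as $M$, with the following properties.
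\begin{enumerate}
\item There is $C=C(\kappa)$ such that
\[
C^{-1}\lambda_j(T)\le\lambda_j(M)\le C\lambda_j(T)\qquad\text{for all }j.
\]
\item For every $\epsilon>0$ there is $L=L(\kappa,\epsilon)$ such that
\[
\left|\frac{\cN_M(\lambda)}{\cN_T(\lambda)}-1\right|\le\epsilon
\]
whenever none of the numbers $a_i\sqrt\lambda$ lies in $[L^{-1},L]$.
\end{enumerate}
\end{thm}

For $\Ric\ge0$ the constant $C$ is universal. The windows in (2) cannot be removed, as products of round spheres of very different radii show. The restriction on the dimension is sharp.

\begin{thm}\label{thm:nine}
Let $N\ge9$ and $C\ge1$. There is a metric with $\Ric\ge0$ on $\mathbb S^N$ for which no flat $N$-torus $T$ satisfies $C^{-1}\lambda_j(T)\le\lambda_j(\mathbb S^N)\le C\lambda_j(T)$ for all $j$.
\end{thm}

Part (2) of Theorem \ref{thm:main} therefore fails as well, since with $\epsilon=\frac12$ it implies part (1) by the doubling property of counting functions.

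The number $8$ comes from the following estimate, which holds in every dimension. Let $\gamma_N\in(0,2)$ be the positive root of
\[
(N-1)\gamma^2=8(2-\gamma),
\]
and note that $\gamma_N>1$ exactly when $N\le8$. We write $p_t(x,y)$ for the heat kernel.

\begin{thm}\label{thm:RH}
Let $N\ge2$, $\kappa\ge0$ and $0<\gamma<\gamma_N$. If $M^N$ is closed and connected with $\Ric\ge-\kappa(\diam M)^{-2}$, then for $0<t\le(\diam M)^2$
\[
\left(\fint_Mp_t(x,x)^\gamma\,d\meas\right)^{1/\gamma}\le C(N,\kappa,\gamma)\exp\left(\fint_M\log p_t(x,x)\,d\meas\right).
\]
\end{thm}

We record two consequences. The first says that the singular Weyl's laws of \cite{DHPW} have no counterpart in low dimensions.

\begin{cor}\label{cor:limit}
Let $(X,\dist,\meas)$ be a compact limit of closed manifolds of dimension $N\le8$ with a uniform lower Ricci bound, and let $n\ge1$ be its essential dimension. Then $X$ satisfies the regular Weyl's law and $\mathcal H^n(X)<\infty$.
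\end{cor}

Ding \cite{Ding} asked whether, for $\Ric\ge0$, a set of small relative volume always carries less than half of the $L^2$ mass of an eigenfunction. This fails on round spheres, and \cite[\S5]{DHPW} asks how many eigenfunctions have the property.

\begin{cor}\label{cor:ding}
Let $M$ be as in Theorem \ref{thm:main} and let $\{f_j\}$ be an orthonormal basis of eigenfunctions. For every Borel set $A\subset M$ and every $\lambda\ge0$,
\begin{equation}\label{eq:ding}
\frac1{\cN_M(\lambda)}\sum_{\lambda_j\le\lambda}\int_Af_j^2\,d\meas\le C(\kappa)\left(\frac{\meas(A)}{\meas(M)}\right)^{1/26}.
\end{equation}
For $N\ge9$ and $\epsilon>0$ there are $M^N$ with $\Ric\ge0$, a set $A$ with $\meas(A)\le\epsilon\,\meas(M)$, and $\lambda$ such that the left side of \eqref{eq:ding} exceeds $1-\epsilon$.
\end{cor}

\begin{rem}
The comparison of a collapsed space with a box goes back to Gromov \cite{GromovW} and Perelman \cite{Perelman}: for nonnegative sectional curvature, the volume is comparable to the product of the Urysohn widths. Under a Ricci bound, $\cN_M(\lambda)$ is comparable to the covering number of $M$ at scale $\lambda^{-1/2}$ \cite{GromovM,LY}. The content of Theorem \ref{thm:main}(1) is the shape of this covering number. Knowing Weyl's law on each limit space would not be enough for this, since a limit forgets all scales that tend to zero along the sequence.

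Two recent papers are close to parts of our argument. Navarro, Pan and Zhu \cite{NPZ} bound $N$ from below in terms of Hausdorff dimensions, for $\RCD(0,N)$ spaces with a large nilpotent symmetry group. Ren \cite{Ren} proves that the logarithm of the density of an $\RCD$ space is locally in $L^2$ and identifies its directional derivatives by a stress identity for the Green kernel. Lemmas \ref{lem:var} and \ref{lem:bmo} below are analogues of these two facts at a positive scale.
\end{rem}

Here is the idea of the proof. Put $S(x)=-\log p_{s^2}(x,x)$, which equals $\log\meas(B_s(x))$ up to a bounded error. Suppose that $M$ looks like $\R^k$ at scale $s$, and let $\Pi$ be the projection onto the $k$ visible directions. Along the flow of a vector field $v$, the volume of an $s$-ball changes only through the collapsed directions, so
\[
2\langle v,\nabla S\rangle-\dv v\approx\langle g-2\Pi,\nabla v\rangle .
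\]
The tensor $g-2\Pi$ is a reflection. Its norm is $\sqrt N$ whatever $k$ is, so we never need to know the dimension at scale $s$, which may vary from place to place. This is made precise in \S\ref{sec:diag}.

In \S\ref{sec:limit} we turn this into a differential inequality along the geodesics of a limit space. If $h$ is the Jacobian along a geodesic and $t$ is the distance to its endpoint, the inequality gives $e^{-S}h\lesssim t^{-(N-1)/8-\epsilon}$. This is integrable for $N\le8$.

In \S\ref{sec:weyl} a stopping time argument transfers the estimate from the limit to all scales of $M$, and we prove Theorems \ref{thm:RH} and \ref{thm:main}. The examples and the corollaries are in \S\ref{sec:nine}.

\section{Preliminaries: Heat kernels and limit spaces}\label{sec:pre}

The case $N=1$ is trivial. Until the end of \S\ref{sec:weyl}, $M$ is closed and connected, of dimension $N\ge2$, with $\diam M=1$ and $\Ric\ge-\kappa$. Positive constants $C,c$ depend only on $N$, $\kappa$ and, once it is introduced, $\gamma$. We write $a\asymp b$ for $c\,b\le a\le Cb$, and $V(x,r)=\meas(B_r(x))$. Integrals with no measure indicated are taken against $\meas$.

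We have $V(x,R)\le C(R/r)^NV(x,r)$ for all $r\le R$, and the $L^2$ Poincar\'e inequality holds on all balls. Put $p_t^x=p_t(x,\cdot)$ and let $P_t$ be the heat semigroup. For $0<t\le1$ the Gaussian estimates \cite{LY,Davies,JLZ} read
\begin{equation}\label{eq:gauss}
p_t^x\ge\frac{c\,e^{-\dist(x,\cdot)^2/3t}}{V(x,\sqrt t)},\qquad
p_t^x+\sqrt t\,|\nabla p_t^x|+t|\Delta p_t^x|\le\frac{Ce^{-\dist(x,\cdot)^2/5t}}{V(x,\sqrt t)}.
\end{equation}
In particular $p_1\ge c/\meas(M)$, so the oscillation of $P_tf$ decays exponentially, and
\begin{equation}\label{eq:grad}
\|\nabla P_tf\|_\infty\le Ct^{-1/2}e^{-ct}\|f\|_\infty\qquad(t>0).
\end{equation}
Bochner's formula and Caccioppoli's inequality give, for $R\le1$,
\begin{equation}\label{eq:bochner}
\int_{B_R(x)}|\Hess u|^2\le C\int_{B_{3R}(x)}\big(|\Delta u|^2+R^{-4}u^2\big).
\end{equation}

Let $Z(t)=\int p_t(x,x)=\sum_je^{-\lambda_jt}$. By \eqref{eq:gauss}, $Z(t/2)\le CZ(t)$ for all $t$. Since $\cN_M(\lambda)\le eZ(1/\lambda)$ and $Z(t)\le\cN_M(\lambda)+e^{-\lambda t/2}Z(t/2)$, taking $t$ to be a large multiple of $1/\lambda$ gives
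\begin{equation}\label{eq:count}
\cN_M(\lambda)\asymp Z(1/\lambda)\qquad(\lambda>0).
\end{equation}

Let $\cX$ be the set of pointed $\RCD(-\kappa,N)$ spaces $(X,x)$ of diameter at least $1$, normalized by $\int(1-\dist(x,\cdot))_+\,d\meas=1$. It is compact and metrizable in the pointed measured Gromov-Hausdorff topology \cite{GMS}, and we fix a metric on it. For $r\le1$, let $(X,x)_r\in\cX$ be obtained by dividing the distance by $r$ and renormalizing the measure.

\begin{defn}
A pair $(o,R)$ with $o\in M$ and $R\le\delta$ is \emph{$(n,\delta)$-flat} if $(M,o)_R$ is $\delta$-close to $\R^n$ and there is a harmonic map $u:B_{4R}(o)\to\R^n$ such that $|\nabla u|\le C(N)$,
\[
\fint_{B_{4R}(o)}\big(|\Gamma-I|+R^2|\Hess u|^2\big)\le\delta,\qquad\text{where }\Gamma_{ab}=\langle\nabla u_a,\nabla u_b\rangle,
\]
and $\big||u(x)-u(y)|-\dist(x,y)\big|\le\delta R$ for all $x,y\in B_{4R}(o)$.
\end{defn}

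We use the following known results.

\begin{enumerate}
\item[(A)] Each $X\in\cX$ has an essential dimension $n\in\{1,\dots,N\}$ such that, for almost every $x$, $(X,x)_r\to\R^n$ as $r\to0$ \cite{MN,BS}. The essential dimension is lower semicontinuous on $\cX$ \cite{Kita}.

\item[(B)] Along a convergent sequence in $\cX$ the heat kernels converge locally uniformly \cite{AHT}. If $x_i\to x$ and $y_i\to y$, then $\langle\nabla p_t^{x_i},\nabla p_t^{y_i}\rangle$ converges strongly in $L^1$ \cite{AH,AHPT}. When the limit function is continuous, it follows that the difference between $\langle\nabla p_t^{x_i},\nabla p_t^{y_i}\rangle$ and any continuous extension of the limit to a common ambient space tends to $0$ in $L^1$ on bounded sets.

\item[(C)] For every $\delta>0$ there is $\delta'>0$ such that $(o,R)$ is $(n,\delta)$-flat whenever $R\le\delta'$ and $(M,o)_R$ is $\delta'$-close to $\R^n$. Conversely, let $(M_i,x_i)$ converge, with $\Ric\ge-o(1)$. Let $u_i$ be harmonic maps to $\R^n$ with $u_i(x_i)=0$ and uniformly bounded gradients, defined on balls about $x_i$ whose radii tend to infinity. If $\fint_{B_L(x_i)}(|\Gamma-I|+|\Hess u_i|^2)\to0$ for every $L$, then a subsequential limit is a product $\R^n\times Y$ and $u_i$ converges to the projection onto $\R^n$. See \cite{CC,BPS}.

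\item[(D)] Let $X$ be an $\RCD(0,N)$ space. Two absolutely continuous probability measures with bounded supports are joined by a unique $W_2$-geodesic, and each point is joined to almost every other point by a unique geodesic \cite{GRS}. For every $p\in X$ there is a disintegration
\begin{equation}\label{eq:needle}
\meas=\int_Q(c_q)_\sharp\big(h_q(r)\,dr\big)\,dq .
\end{equation}
Here the $c_q:(0,\ell_q)\to X$ are pairwise disjoint unit speed geodesics with $\dist(p,c_q(r))=r$, and $h_q^{1/(N-1)}$ is positive and concave on $(0,\ell_q)$ \cite{CM1,CM2,Deng}.
\end{enumerate}

\section{Geometry of the diagonal heat kernel}\label{sec:diag}

For $0<r\le1$ put
\[
S_r(x)=-\log p_{r^2}(x,x).
\]
By \eqref{eq:gauss}, $|S_r(x)-\log V(x,r)|\le C$.

\subsection{A variation formula}

We write $a\odot b=\frac12(a\otimes b+b\otimes a)$. Norms of tensors are Hilbert-Schmidt norms. With $\tau=r^2$, define a symmetric $2$-tensor in the second variable by
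\[
k_r(x,\cdot)=\frac1{p_\tau(x,x)}\left[(p^x_{\tau/2})^2g+2\int_0^{\tau/2}\Big(\dv(p^x_\sigma\nabla p^x_{\tau-\sigma})\,g-2\nabla p^x_\sigma\odot\nabla p^x_{\tau-\sigma}\Big)d\sigma\right].
\]

\begin{lem}\label{lem:var}
For every smooth vector field $v$ and every $x\in M$,
\begin{equation}\label{eq:var}
\langle v,\nabla S_r\rangle(x)=\int\langle k_r(x,z),\nabla v(z)\rangle\,d\meas(z).
\end{equation}
Moreover
\begin{equation}\label{eq:kernel}
\int|k_r(x,z)|\,e^{\dist(x,z)^2/10r^2}\le C,
\end{equation}
whether the integral is taken in $x$ or in $z$.
\end{lem}

\begin{proof}
Put $a=p^x_\sigma$, $b=p^x_{\tau-\sigma}$ and $I(\sigma)=\int a\langle v,\nabla b\rangle$. Integration by parts gives
\begin{align*}
I'(\sigma)&=\int\Delta a\,\langle v,\nabla b\rangle+\Delta b\,\big(\langle v,\nabla a\rangle+a\dv v\big)\\
&=\int-2\langle\nabla a\odot\nabla b,\nabla v\rangle-\big\langle v,\nabla\langle\nabla a,\nabla b\rangle\big\rangle+a\,\Delta b\,\dv v\\
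&=\int\big\langle\dv(a\nabla b)\,g-2\nabla a\odot\nabla b,\nabla v\big\rangle .
\end{align*}
By the symmetry of the heat kernel, $2I(0^+)$ is the derivative of $x\mapsto p_\tau(x,x)$ along $v$. Also $2I(\tau/2)=-\int(p^x_{\tau/2})^2\dv v$. Integrating $I'$ over $(0,\tau/2)$ proves \eqref{eq:var}.

For $\sigma\le\tau/2$, \eqref{eq:gauss} gives $b+r|\nabla b|+r^2|\Delta b|\le Cp_\tau(x,x)$. Hence
\[
|k_r(x,\cdot)|\le Cp^x_{\tau/2}+C\int_0^{\tau/2}\big(r^{-1}|\nabla p^x_\sigma|+r^{-2}p^x_\sigma\big)\,d\sigma .
\]
Now \eqref{eq:kernel} follows from \eqref{eq:gauss} and doubling.
\end{proof}

Set $K_r(z)=\int k_r(x,z)\,d\meas(x)$. By \eqref{eq:kernel}, $|K_r|\le C$.

\subsection{Mean oscillation}

Write $A_s(x,R)=\fint_{B_R(x)}S_s$.

\begin{lem}\label{lem:bmo}
For all $s\le1$, $o\in M$ and $R>0$ we have $\fint_{B_R(o)}|S_s-A_s(o,R)|^2\le C$.
\end{lem}

\begin{proof}
We may assume $R\le1$. Put $S=S_s$ and $B=B_R(o)$. Integrating \eqref{eq:var} with $v=\nabla u$ gives
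\begin{equation}\label{eq:dual}
\left|\int S\,\Delta u\right|\le C\int|\Hess u|\qquad\text{for all }u\in C^\infty(M).
\end{equation}

Let $f\in C_c^\infty(B)$ and $u=\int_0^{R^2}P_tf\,dt$, so that $\Delta u=P_{R^2}f-f$. By \eqref{eq:bochner} and the Davies-Gaffney estimate,
\[
\int_{B_R(y)}|\Hess u|\le CV(y,R)^{1/2}e^{-c\,\dist(o,y)^2/R^2}\|f\|_2 .
\]
Summing over a maximal $R$-separated set gives $\int|\Hess u|\le C\meas(B)^{1/2}\|f\|_2$. By \eqref{eq:dual} and duality, $\fint_B|S-P_{R^2}S|^2\le C$.

In the same way \eqref{eq:gauss} and \eqref{eq:bochner} give $\int|\Hess p^x_t|\le C/t$ for $t\le1$. So \eqref{eq:dual} yields $\|\Delta P_tS\|_\infty\le C/\min\{t,1\}$ for all $t>0$. By \eqref{eq:grad},
\[
\|\nabla P_{R^2}S\|_\infty\le\int_{R^2}^\infty\|\nabla P_{t/2}\Delta P_{t/2}S\|_\infty\,dt\le C/R .
\]
Thus $P_{R^2}S$ oscillates by at most $C$ on $B$, and the lemma follows.
\end{proof}

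\subsection{The size of $2K_r-g$}

Put $D_r=(|2K_r-g|^2-N)_+$. This function is bounded by $C$, and we now show that it is small at most scales.

\begin{lem}\label{lem:most}
There is a function $\omega(\Lambda)$, depending only on $N$ and $\kappa$ and tending to $0$ as $\Lambda\to\infty$, such that for all $o\in M$ and $R\le1$
\[
\frac1{\log\Lambda}\int_{R/\Lambda}^R\ \fint_{B_R(o)}D_r\ \frac{dr}r\le\omega(\Lambda).
\]
\end{lem}

\begin{proof}
Let $e:\cX\to\R$ be the distance to the finite set $\{\R^1,\dots,\R^N\}$.

\emph{Step 1: $\fint_{B_r(x)}D_r$ tends to $0$ with $e((M,x)_r)$, uniformly in $M$, $x$ and $r$.} The tensor $K_r$ is compatible with rescaling the metric and the measure. So take $r=1$ and a sequence of rescaled manifolds converging to $\R^n$. Put $q_t(z)=p_t(z,z)$, $q=q_1$, and $\dot q=\partial_tq_t|_{t=1}$. By the semigroup law, the tensor
\[
G(z)=\int\nabla p^x_\sigma(z)\otimes\nabla p^x_{1-\sigma}(z)\,d\meas(x)
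\]
does not depend on $\sigma$. It is the pull-back metric of \cite{BBG,AHPT}. The semigroup law also gives
\begin{equation}\label{eq:Kapprox}
\int\frac{q(x)}{q(z)}\,k_1(x,z)\,d\meas(x)=g+\frac{\tr G+\dot q}q\,g-\frac{2G}q .
\end{equation}

By (B), $q_t$ converges locally uniformly to a constant multiple of $t^{-n/2}$. Since $q_t$ is convex in $t$, we get $\dot q/q\to-n/2$ locally uniformly. The ratio $q(x)/q(z)$ tends to $1$ locally uniformly and grows at most polynomially in $\dist(x,z)$. By \eqref{eq:kernel}, the left side of \eqref{eq:Kapprox} therefore differs from $K_1$ by $o(1)$ on bounded sets.

Taking $\sigma=\frac12$, we have
\[
\tr G=\int|\nabla p^x_{1/2}|^2\,d\meas(x),\qquad|G|^2=\iint\langle\nabla p^x_{1/2},\nabla p^y_{1/2}\rangle^2\,d\meas(x)\,d\meas(y).
\]
By (B) and \eqref{eq:gauss}, both functions converge in measure on bounded sets to their Euclidean values. On $\R^n$ the tensor $\Pi=2G/q$ is the Euclidean metric. So along the sequence $\tr\Pi\to n$ and $|\Pi|^2\to n$, and the middle term of \eqref{eq:Kapprox} tends to $0$. Hence, in measure,
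\[
|2K_1-g|^2=|g-2\Pi|^2+o(1)=N-4\tr\Pi+4|\Pi|^2+o(1)\to N .
\]
As $D_1$ is bounded, Step 1 follows.

\emph{Step 2.} By Fubini's theorem and doubling, $\fint_{B_R(o)}D_r\le C\fint_{B_{2R}(o)}\fint_{B_r(x)}D_r$. By Step 1 it is enough to show that
\[
\mathcal E=\frac1{\log\Lambda}\int_{R/\Lambda}^R\ \fint_{B_{2R}(o)}e((M,x)_r)\,d\meas(x)\,\frac{dr}r
\]
tends to $0$ along any sequence of data $(M,o,R,\Lambda)$ with $\Lambda\to\infty$.

For $0<a<1$ put $e_a(X,x)=\int(1-\dist(x,y))_+\,e((X,y)_a)\,d\meas(y)$. These functions are continuous and uniformly bounded on $\cX$, and by (A) they tend to $0$ pointwise as $a\to0$. Let $\mathbb P$ be the law of $(M,x)_r$ when $x$ is uniform in $B_{3R}(o)$ and $\log r$ is uniform in $[\log(R/\Lambda),\log R]$. Replacing $r$ by $ar$ and using Fubini's theorem again gives
\[
\mathcal E\le C\int_\cX e_a\,d\mathbb P+C\,\frac{\log(1/a)}{\log\Lambda}.
\]
Any subsequence has a further subsequence along which $\mathbb P$ converges weakly to some $\mathbb P_\infty$. Along it, $\limsup\mathcal E\le C\int e_a\,d\mathbb P_\infty$. Now let $a\to0$.
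\end{proof}

\section{Exponential integrability in the limit}\label{sec:limit}

This section proves the following estimate. Its point is that $C_0$ does not depend on $r$.

\begin{prop}\label{prop:step}
Let $0<\gamma<\gamma_N$. There is $C_0=C_0(N,\kappa,\gamma)$ with the following property. For every $r\in(0,1)$ there is $\eta\in(0,r)$, depending only on $r,N,\kappa,\gamma$, such that for $o\in M$, $R\le\eta$ and $s\le\eta R$,
\[
\fint_{B_R(o)}e^{\gamma(A_s(o,R)-A_s(x,rR))}\,d\meas(x)\le C_0 .
\]
\end{prop}

Choose $N'>N$ so that
\begin{equation}\label{eq:beta}
\beta:=\frac{(N'-1)\gamma^2}{8(2-\gamma)}<1 .
\end{equation}
A large number $\Lambda=\Lambda(N,\kappa,\gamma)$ will be fixed in Lemma \ref{lem:CS}.

Take any sequence $(M_i,o_i,R_i,s_i)$ with $R_i\to0$ and $s_i/R_i\to0$. In this section $M_i$ denotes the rescaled space $(M_i,o_i)_{R_i}$, with its normalized measure $\meas_i$, and lengths are measured there. Thus $s_i\to0$ and $\Ric\ge-o(1)$. After passing to a subsequence, $(M_i,o_i)$ converges to an $\RCD(0,N)$ space $(X,\dist,\meas,o)$. Put
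\[
\Sigma_i=\frac1{\log\Lambda}\int_{s_i}^{\Lambda s_i}S_r\,\frac{dr}r-c_i ,
\]
with the constant $c_i$ chosen so that $\Sigma_i$ has mean zero on $B_1(o_i)$. By doubling,
\begin{equation}\label{eq:close}
|\Sigma_i+c_i-S_{s_i}|\le C .
\end{equation}
Lemma \ref{lem:bmo} and doubling give $\int_{B_L(o_i)}\Sigma_i^2\le CL^{N+1}$ for $L\ge1$. Passing to a further subsequence, $\Sigma_i\meas_i$ converges weakly on bounded sets to $\Sigma\,\meas$, where
\begin{equation}\label{eq:growth}
\int_{B_L(o)}\Sigma^2\le CL^{N+1}\qquad(L\ge1).
\end{equation}

\subsection{An inequality for the entropy}

\begin{lem}\label{lem:CS}
If $\Lambda$ is large enough, the following holds. Fix $b>0$ and $\delta\in(0,1)$. For all large $i$, all probability measures $\mu$ on $B_b(o_i)$, all $t\in[\delta,1]$ and all smooth vector fields $v$, the density $\rho$ of $P_t\mu$ satisfies
\[
\left(\int\rho\,\big(2\langle v,\nabla\Sigma_i\rangle-\dv v\big)\right)^2\le N'\int\rho\,|\nabla v|^2 .
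\]
\end{lem}

\begin{proof}
Write $|z|=1+\dist(o_i,z)$. Constants $C'$ in this proof may depend on $b$ and $\delta$. By \eqref{eq:gauss} and Hamilton's gradient estimate \cite{Hamilton},
\[
\rho(z)\le C'e^{-|z|^2/C'},\qquad|\nabla\log\rho|(z)\le C'|z| .
\]
For small $r$ it follows that
\[
|\rho(x)/\rho(z)-1|\le C'r|z|\,e^{C'r^2|z|^2}e^{\dist(x,z)^2/10r^2}.
\]
By \eqref{eq:var} and \eqref{eq:kernel},
\[
\int\rho\,\big(2\langle v,\nabla S_r\rangle-\dv v\big)=\int\rho\,\langle2K_r-g+E_r,\nabla v\rangle,\qquad|E_r(z)|\le C'r|z|\,e^{C'r^2|z|^2}.
\]
In particular $\int\rho|E_r|^2\to0$, uniformly for $r\le\Lambda s_i$.

Next, cover $M_i$ by balls of radius $\Lambda s_i$ with bounded overlap. Within any fixed bounded set, $\rho$ varies by a factor at most $2$ on each of these balls once $i$ is large. The tails of $\rho$ are uniformly small. So Lemma \ref{lem:most} gives
\[
\frac1{\log\Lambda}\int_{s_i}^{\Lambda s_i}\int\rho\,|2K_r-g|^2\,\frac{dr}r\le N+C\omega(\Lambda)+o(1),
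\]
where $C$ does not depend on $b$ or $\delta$. Fix $\Lambda$ with $N+C\omega(\Lambda)<N'$ and apply the Cauchy-Schwarz inequality.
\end{proof}

For locally integrable functions $E,F$ on an open interval, consider the condition
\begin{equation}\label{eq:weak}
\int\big(\theta''E+2(\theta\zeta)'F+N'\theta\zeta^2\big)\ge0\qquad\text{for all }\theta,\zeta\in C_c^\infty,\ \theta\ge0 .
\end{equation}
Optimizing in $\zeta$ shows that it implies $F\in H^1_{\mathrm{loc}}$ and $E''\ge(F')^2/N'$ in the sense of distributions. We use the form \eqref{eq:weak} because it is affine in $(E,F)$ and stable under $L^1_{\mathrm{loc}}$ limits.

Write $\Ent(\rho\,\meas)=\int\rho\log\rho$. The next proof uses the action computation of \cite{OW,DS}.

\begin{lem}\label{lem:entropy}
Let $(\mu_a)_{a\in[0,1]}$ be a $W_2$-geodesic in $X$ with uniformly bounded supports and densities. Then
\[
E(a)=\Ent(\mu_a),\qquad F(a)=E(a)+2\int\Sigma\,d\mu_a
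\]
satisfy \eqref{eq:weak} on $(0,1)$.
\end{lem}

\begin{proof}
Approximate $\mu_0$ and $\mu_1$ by probability measures on $M_i$ with uniformly bounded supports. Join them by geodesics $(\mu^i_a)$, of length $W_i$. By the uniqueness in (D), $\mu^i_a\to\mu_a$ for every $a$.

Represent $(\mu_a^i)$ by a probability measure on geodesics $c$ of $M_i$. Let $j_a$ be the vector-valued measure obtained by averaging $c'(a)\delta_{c(a)}$. Let $\vec\Delta=\tr\nabla^2-\Ric$ be the Hodge Laplacian on vector fields, which commutes with $\nabla$ and $\dv$. Fix $\theta,\zeta$ and small $\delta,U>0$. For $u\in[0,U]$ put
\[
t=\delta+u\theta(a),\qquad\rho=P_t\mu^i_a,\qquad j=e^{t\vec\Delta}j_a-u\theta'(a)\nabla\rho,\qquad v=j/\rho .
\]
These are smooth in all variables and satisfy
\[
\partial_a\rho+\dv j=0,\qquad\partial_u\rho=\theta\Delta\rho,\qquad\partial_uj=\theta\vec\Delta j-\theta'\nabla\rho .
\]
Let $E_i=\int\rho\log\rho$ and $F_i=E_i+2\int\rho\,\Sigma_i$, as functions of $(a,u)$. Then
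\[
\partial_aE_i=-\int\rho\dv v,\qquad\partial_aF_i=\int\rho\,\big(2\langle v,\nabla\Sigma_i\rangle-\dv v\big).
\]
Integration by parts gives
\begin{equation}\label{eq:dissip}
\int2\langle v,\vec\Delta(\rho v)\rangle-|v|^2\Delta\rho=-2\int\rho\,\big(|\nabla v|^2+\Ric(v,v)\big).
\end{equation}
Hence the action $\mathcal A(u)=\int_0^1\int\rho|v|^2\,d\meas_i\,da$ satisfies
\begin{equation}\label{eq:action}
\tfrac12\mathcal A'(u)=\int_0^1\theta''E_i\,da-\int_0^1\theta\int\rho\,\big(|\nabla v|^2+\Ric(v,v)\big)\,d\meas_i\,da .
\end{equation}

Since $|e^{\delta\vec\Delta}j_a|\le(1+o(1))P_\delta|j_a|$, we have $\mathcal A(0)\le W_i^2+o(1)$. The endpoints of the curve $a\mapsto\rho$ are $P_\delta\mu_0^i$ and $P_\delta\mu_1^i$, and $W_2(P_\delta\mu,\mu)\le C\sqrt\delta$. So $\mathcal A(U)\ge W_i^2-CW_i\sqrt\delta$. For fixed $\delta$ the functions $E_i$ are uniformly bounded. By \eqref{eq:action} and Gronwall's lemma so is $\mathcal A$, and the Ricci integral in \eqref{eq:action} is at least $-o(1)$.

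By Lemma \ref{lem:CS}, for large $i$,
\[
\int\rho|\nabla v|^2\ge(\partial_aF_i)^2/N'\ge2\zeta\,\partial_aF_i-N'\zeta^2 .
\]
Integrating \eqref{eq:action} over $[0,U]$ therefore gives
\[
\int_0^U\int_0^1\big(\theta''E_i+2(\theta\zeta)'F_i+N'\theta\zeta^2\big)\,da\,du\ge-CW_i\sqrt\delta-o(1).
\]

Let $i\to\infty$. By (B), \eqref{eq:gauss} and the $L^2$ bounds on $\Sigma_i$, the functions $E_i$ and $F_i$ converge boundedly to the corresponding quantities for $P_t\mu_a$ and $\Sigma$. As $t\to0$, the densities of $P_t\mu_a$ stay bounded, have uniform Gaussian tails, and converge in $L^1$ to that of $\mu_a$. By \eqref{eq:growth} those quantities converge boundedly to $E(a)$ and $F(a)$. Now let $\delta\to0$, divide by $U$, and let $U\to0$.
\end{proof}

\subsection{Localization to geodesics}

Fix $p\in X$ and the disintegration \eqref{eq:needle}. Put
\[
\phi_q=\log h_q,\qquad G_q=\phi_q-2\,\Sigma\circ c_q .
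\]
We pass from measures to single geodesics by the method of shrinking intervals from \cite{CM1}.

\begin{lem}\label{lem:needle}
For almost every $q$ we have $G_q\in H^1_{\mathrm{loc}}(0,\ell_q)$ and
\[
-\phi_q''\ge\frac{(G_q')^2}{N'-1}
\]
in the sense of distributions.
\end{lem}

\begin{proof}
Let $I_0,I_1\subset(0,\ell)$ be compact intervals with rational endpoints, and put $I_a=(1-a)I_0+aI_1$. Let $Q'\subset\{q\mid\ell_q>\ell\}$ have finite positive measure, and assume that for $q\in Q'$ the functions $|\phi_q|$ are uniformly bounded on $\bigcup_aI_a$. Let $\mu_a$ be the average over $Q'$ of the images under $c_q$ of the uniform probability measure on $I_a$.

The $1$-Lipschitz function $\dist(p,\cdot)$ maps $(\mu_a)$ to a $W_2$-geodesic in $\R$, and moving along the $c_q$ has the same cost. So $(\mu_a)$ is a geodesic, and its densities are bounded. Up to a constant, its functions $E$ and $F$ are the averages over $Q'$ of
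\[
E_q(a)=-\log|I_a|-\fint_{I_a}\phi_q,\qquad F_q(a)=-\log|I_a|-\fint_{I_a}G_q .
\]
Apply Lemma \ref{lem:entropy}. As $Q'$ is arbitrary and countably many test functions suffice, $(E_q,F_q)$ satisfies \eqref{eq:weak} for almost every $q$. By continuity this holds, for almost every $q$, for all nondegenerate compact intervals $I_0,I_1\subset(0,\ell_q)$.

Fix such a $q$. Let $w$ be an affine function that is positive on $[r_0,r_1]\subset(0,\ell_q)$. Take $I_a$ to have center $r=(1-a)r_0+ar_1$ and length $\epsilon w(r)$, and let $\epsilon\to0$. We obtain \eqref{eq:weak} on $(r_0,r_1)$ for the pair $(-\log w-\phi_q,\,-\log w-G_q)$. Thus $G_q\in H^1_{\mathrm{loc}}$, and the absolutely continuous part of $\phi_q''$ satisfies
\[
-\phi_q''+y^2\ge(G_q'+y)^2/N'\quad\text{a.e.},\qquad\text{where }y=w'/w .
\]
Using countably many choices of $w,r_0,r_1$, at almost every point this holds for all real $y$. Take $y=G_q'/(N'-1)$. The singular part of $-\phi_q''$ is nonnegative because $\phi_q$ is concave.
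\end{proof}

From now on we use the continuous representative of $\Sigma\circ c_q$, and we put $w_q=e^{-\gamma\Sigma\circ c_q}h_q$.

\begin{lem}\label{lem:ode}
For almost every $q$, every finite $b\in(0,\ell_q]$ and every $r_0\in[b/4,b/2]$,
\[
\int_{b/2}^bw_q(r)\,dr\le C\,b\,w_q(r_0).
\]
\end{lem}

\begin{proof}
Use the variable $t=b-r\in(0,b)$, drop the index $q$, and put $H=d\phi/dt$ and $\alpha=1-\gamma/2>0$. Then $\log w=\alpha\phi+\frac\gamma2G$. By Lemma \ref{lem:needle} and \eqref{eq:beta},
\[
\frac\gamma2|G'|\le\alpha t\,\frac{(G')^2}{N'-1}+\frac{\gamma^2(N'-1)}{16\alpha t}\le-\alpha tH'+\frac\beta t .
\]
So $\log w-\alpha tH+\beta\log t$ is nondecreasing in $t$.

The concavity of $h^{1/(N-1)}$ gives $-(N-1)/(b-t)\le H\le(N-1)/t$. Hence $|tH|\le3(N-1)$ for $t\le3b/4$. With $t_0=b-r_0\in[b/2,3b/4]$ we conclude that
\[
w(t)\le C\,(t_0/t)^\beta\,w(t_0)\qquad(0<t\le t_0).
\]
Since $\beta<1$, we can integrate over $0<t<b/2$.
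\end{proof}

\subsection{Proof of Proposition \ref{prop:step}}

We first show that
\begin{equation}\label{eq:exp}
\int_{B_2(o)}e^{-\gamma\Sigma}\,d\meas\le C .
\end{equation}
Write $B=B_2(o)$ and $\nu=e^{-\gamma\Sigma}\meas$. The midpoint $z(x,p)\in B_4(o)$ is defined for almost every pair $x,p\in B$. Let $\Omega=\{y\in B_4(o)\mid\Sigma(y)\ge-C_1\}$. By \eqref{eq:growth} we can fix $C_1$ so that $\meas(B_4(o)\setminus\Omega)\le2^{-N-1}\meas(B)$.

For fixed $x$, the disintegration \eqref{eq:needle} centered at $x$ satisfies $h_q(r)\le2^{N-1}h_q(r/2)$. So the set of $p\in B$ with $z(x,p)\notin\Omega$ has measure at most $2^N\meas(B_4(o)\setminus\Omega)\le\meas(B)/2$. By Tonelli's theorem,
\begin{equation}\label{eq:tonelli}
\nu(B)\le2\fint_B\nu\big(\{x\in B\mid z(x,p)\in\Omega\}\big)\,d\meas(p).
\end{equation}

Now fix $p$ and use the disintegration centered at $p$. Split $(0,\min\{\ell_q,4\})$ into intervals $(b/2,b)$, with $b=2^{-l}\min\{\ell_q,4\}$ and $l\ge0$. Such an interval contributes to the integrand of \eqref{eq:tonelli} only if $\Sigma(c_q(r_0))\ge-C_1$ for some $r_0\in[b/4,b/2]$. In that case, by Lemma \ref{lem:ode} and concavity, its contribution is at most
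\[
Cb\,h_q(r_0)\le C\int_{b/4}^{b/2}h_q .
\]
Summing over $l$ and integrating in $q$, the integrand of \eqref{eq:tonelli} is at most $C\meas(B_2(p))\le C$. This proves \eqref{eq:exp}.

Fix $r\in(0,1)$. Spheres in $X$ are $\meas$-null and $\Sigma_i$ is locally bounded in $L^2$. So $\fint_{B_r(x_i)}\Sigma_i\to\fint_{B_r(x)}\Sigma$ whenever $x_i\to x$. By Jensen's inequality, doubling and \eqref{eq:exp},
\[
\lim_{i\to\infty}\fint_{B_1(o_i)}\exp\Big(-\gamma\fint_{B_r(x)}\Sigma_i\Big)\,d\meas_i(x)\le\fint_{B_1(o)}\fint_{B_r(x)}e^{-\gamma\Sigma}\le C .
\]
By \eqref{eq:close}, the upper limit along our subsequence of the quantity in Proposition \ref{prop:step} is at most a constant $C_2(N,\kappa,\gamma)$. The original sequence was arbitrary, so the proposition holds with $C_0=C_2+1$. \qed

\section{Reverse H\"older inequality and Weyl's law of $M$}\label{sec:weyl}

Iterating Proposition \ref{prop:step} directly would lose a factor $C_0$ at every step. We will arrange that, outside a small set, this factor is lost only when the visible dimension increases, and so at most $N$ times.

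\subsection{Decomposition of balls}

For $2\le k\le N$, the spaces $\R^{k-1}\times Y\in\cX$ with $\diam Y\ge\frac12$ form a compact set, and they have essential dimension at least $k$. By (A), this set has a compact neighborhood $\cX_k$ consisting of spaces of essential dimension at least $k$. Put $\cX_1=\cX$ and $\cX_{N+1}=\emptyset$. Taking unions, we may assume $\cX_k\supset\cX_{k+1}$. We say that $(x,R)$ has \emph{rank at least $k$} if $(M,x)_R\in\cX_k$.

\begin{lem}\label{lem:rank}
For every $\delta>0$ there is a finite set $\mathcal R_\delta\subset(0,1)$, depending only on $N,\kappa,\delta$, with the following property. If $(o,R)$ has rank at least $k$, then there are $r\in\mathcal R_\delta$ and $n\ge k$ such that $(x,rR)$ is $(n,\delta)$-flat for all $x\in B_R(o)$ outside a set of measure at most $\delta V(o,R)$.
\end{lem}

\begin{proof}
Take $\delta'$ from (C). Let $(X,o)\in\cX_k$ have essential dimension $n$. By (A) there is $r<\delta'$ such that the points $x$ for which $(X,x)_r$ has distance less than $\delta'$ from $\R^n$ fill more than a fraction $1-\delta$ of $B_1(o)$. For fixed $r$ and $n$ this is an open condition on $(X,o)$. Now use the compactness of $\cX_k$.
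\end{proof}

In the next lemma the constants $C$ do not depend on $\delta$. The Hessian stopping rule is the usual one for propagating splitting maps, as in \cite{BPS}.

\begin{lem}\label{lem:flat}
There is $\delta_0=\delta_0(N,\kappa)>0$ with the following property. Let $(o,R)$ be $(n,\delta)$-flat with $\delta\le\delta_0$, and let $0<s\le R$. Then $B_R(o)$ is covered by finitely many balls $B_{r_j}(x_j)$, with $x_j\in B_R(o)$, $s\le r_j\le R$ and $\sum_jV(x_j,r_j)\le CV(o,R)$, such that:
\begin{enumerate}
\item Apart from exceptional balls of total measure at most $C\sqrt\delta\,V(o,R)$, either $r_j=s$ or $(x_j,r_j)$ has rank at least $n+1$.
\item For all $j$ and $r\in[r_j,R]$,
\[
V(x_j,r)\asymp(r/R)^nV(o,R),\qquad|A_s(x_j,r)-A_s(o,R)|\le C .
\]
\item For every $\epsilon>0$ there are $\delta_1,L_1$, depending only on $N,\kappa,\epsilon$, such that if $\delta\le\delta_1$ and $y\in B_{r_j}(x_j)$, then $\log(r^np_{r^2}(y,y))$ oscillates by at most $\epsilon$ for $r\in[L_1r_j,R]$.
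\end{enumerate}
\end{lem}

\begin{proof}
Let $u$ be the map in the definition of flatness. For $x\in B_R(o)$ define, with $\sup\emptyset=0$,
\begin{align*}
r_H(x)&=\sup\Big\{r\le R\ \Big|\ rR\fint_{B_{3r}(x)}|\Hess u|^2>\sqrt\delta\Big\},\\
r_F(x)&=\sup\Big\{\dist(x,y)\ \Big|\ y\in B_{3R}(x),\ |u(y)-u(x)|<\tfrac23\dist(x,y)\Big\},
\end{align*}
and $r(x)=\max\{s,r_H(x),r_F(x)\}$. Flatness gives $r_H(x)<R$ and $r_F(x)\le3\delta R$.

For $r\in[r(x),R]$ let $\Gamma_r$ be the mean of $\Gamma$ on $B_{3r}(x)$, and put $\sigma(r)=\delta^{1/4}(r/R)^{1/2}$. The Poincar\'e inequality and summation over dyadic scales give
\begin{equation}\label{eq:gram}
\fint_{B_{3r}(x)}\big(r^2|\Hess u|^2+|\Gamma-\Gamma_r|^2\big)\le C\sigma(r)^2,\qquad|\Gamma_r-I|\le C\delta^{1/4}.
\end{equation}
By Vitali's lemma choose points $x_j$, with $r_j=r(x_j)$, so that the balls $B_{r_j/5}(x_j)$ are disjoint and the balls $B_{r_j}(x_j)$ cover $B_R(o)$.

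(1) Call $j$ exceptional if $r_j=r_H(x_j)$. On $B_{r_j/5}(x_j)$, the uncentered maximal function of $|\Hess u|^21_{B_{4R}(o)}$ is then at least $\sqrt\delta R^{-2}$. The weak $(1,1)$ inequality gives the bound on the total measure.

If $j$ is not exceptional and $r_j\ne s$, then $r_j=r_F(x_j)$. There is $y$ with $\dist(x_j,y)=r_j$ and $|u(y)-u(x_j)|\le\frac23r_j$. Consider a sequence of such configurations with $\delta\to0$, rescaled by $r_j$. Since $R/r_j\to\infty$, \eqref{eq:gram} and (C) show that every limit is $\R^n\times Y$. The point $y$ shows that $\diam Y\ge\sqrt5/3>\frac12$. Hence for small $\delta$ the pair $(x_j,r_j)$ has rank at least $n+1$. If $n=N$, no such limit exists, so this case does not occur.

(2) Fix $x=x_j$ and assume $u(x)=0$. Let $\varphi:\R^n\to[0,1]$ be a smooth radial function that is supported in the unit ball and equals $1$ on the ball of radius $\frac12$. For $r\in[r_j,R]$ put
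\[
\psi_r=\varphi(u/r)\,1_{B_{3R}(x)},\qquad m(r)=\int\psi_r,\qquad\bar S(r)=\frac1{m(r)}\int\psi_rS_s .
\]
Since $r\ge r_F(x)$, the function $\psi_r$ is smooth and vanishes outside $B_{3r/2}(x)$. It equals $1$ on $B_{cr}(x)$. Thus $m(r)\asymp V(x,r)$, and $|\bar S(r)-A_s(x,r)|\le C$ by Lemma \ref{lem:bmo}.

Let $W=\sum_{a,b}(\Gamma_r^{-1})_{ab}\,u_a\nabla u_b$. Since $u$ is harmonic,
\begin{equation}\label{eq:dilate}
r\partial_r\psi_r=n\psi_r-\dv(\psi_rW)+E,\qquad|E|\le C|\Gamma-\Gamma_r|\,1_{B_{3r/2}(x)} .
\end{equation}
Integrating over $M$ and using \eqref{eq:gram} gives
\begin{equation}\label{eq:mass}
\big|r\partial_r\log(m(r)/r^n)\big|\le C\sigma(r).
\end{equation}
As $\int_0^R\sigma(r)\,dr/r=2\delta^{1/4}$, the volume estimate follows.

Multiplying \eqref{eq:dilate} by $S_s-\bar S(r)$ and integrating gives
\[
m(r)\,r\bar S'(r)=\int E\,(S_s-\bar S(r))+\int\psi_r\langle W,\nabla S_s\rangle .
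\]
The first integral is at most $C\sigma(r)V(x,r)$ in absolute value, by \eqref{eq:gram} and Lemma \ref{lem:bmo}. For the second, apply \eqref{eq:var} to $v=\chi\nabla u_b$, where $\chi$ is supported in $B_{3r}(x)$, equals $1$ on $B_{2r}(x)$, and satisfies $|\nabla\chi|\le2/r$. By \eqref{eq:kernel},
\[
r\int_{B_{3r/2}(x)}|\langle\nabla u_b,\nabla S_s\rangle|\le Cr\int_{B_{3r}(x)}|\Hess u|+Ce^{-r^2/40s^2}V(x,r).
\]
Since $|u|\le r$ on the support of $\psi_r$, we obtain $|r\bar S'(r)|\le C\sigma(r)+Cs/r$. The integral of this bound over $[r_j,R]$ against $dr/r$ is at most $C$. Finally $|A_s(x,R)-A_s(o,R)|\le C$ by Lemma \ref{lem:bmo}.

(3) By \eqref{eq:mass} it is enough to show that
\[
m(r)\,p_{r^2}(y,y)\to(4\pi)^{-n/2}\int_{\R^n}\varphi
\]
along any sequence of configurations with $\delta\to0$, $r\le R$ and $r_j/r\to0$. Rescale by $r$ and pass to a subsequence. If $R/r$ stays bounded, then by flatness the limit is $\R^n$ and $u$ converges to an isometry onto its image. If $R/r\to\infty$, the limit is $\R^n\times Y$ by \eqref{eq:gram} and (C), and $Y$ is a point because $r_F(x_j)/r\to0$. In both cases the claim follows from (B).
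\end{proof}

\subsection{Proof of Theorem \ref{thm:RH}}

Fix $M$ and $s\le1$, and let $\gamma'=(\gamma+\gamma_N)/2$. Let $\delta\le\delta_0$ be a small number to be chosen. Let $\eta$ be the least of the numbers given by Proposition \ref{prop:step} for the exponent $\gamma'$ and the ratios $r\in\mathcal R_\delta$. Define
\[
J(x,R)=\fint_{B_R(x)}e^{\gamma(A_s(x,R)-S_s)},
\]
and let $J_k$ be the supremum of $J(x,R)$ over all pairs of rank at least $k$ with $R\le\eta$. Each $J_k$ is finite because $S_s$ is continuous, and $J_{N+1}=0$. Below, only the constants written $C(\delta)$ depend on $\delta$.

Let $(o,R)$ be $(n,\delta)$-flat with $s\le R\le\eta$. Since $J(x,s)\le C$ by doubling, Lemma \ref{lem:flat} gives
\begin{equation}\label{eq:Jflat}
J(o,R)\le C\sum_j\frac{V(x_j,r_j)}{V(o,R)}\,J(x_j,r_j)\le C\big(1+J_{n+1}+\sqrt\delta\,J_1\big).
\end{equation}

Now let $(o,R)$ have rank at least $k$, with $R\le\eta$. If $s>\eta R$, then $J(o,R)\le C(\delta)$ by doubling. Otherwise take $r$ and $n\ge k$ from Lemma \ref{lem:rank}, and note that $s\le rR$. By Fubini's theorem and doubling,
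\[
J(o,R)\le C\fint_{B_R(o)}e^{\gamma(A_s(o,R)-A_s(x,rR))}J(x,rR)\,d\meas(x).
\]
Where $(x,rR)$ is $(n,\delta)$-flat we use \eqref{eq:Jflat} and Proposition \ref{prop:step}. On the remaining set we use $J\le J_1$, H\"older's inequality and Proposition \ref{prop:step}. With $a=\min\{\frac12,1-\gamma/\gamma'\}$ this gives
\[
J_k\le CJ_{k+1}+C\delta^aJ_1+C(\delta)\qquad(1\le k\le N).
\]
Hence $J_1\le C\delta^aJ_1+C(\delta)$. Fixing $\delta$ small, we obtain $J_1\le C$.

Finally cover $M$ by at most $C$ balls of radius $\eta$. By Lemma \ref{lem:bmo} the mean of $S_s$ on each of them differs from $\fint_MS_s$ by at most $C$. So $\fint_Me^{-\gamma S_s}\le C\exp(-\gamma\fint_MS_s)$, which is the theorem with $t=s^2$. \qed

\subsection{Measure of balls at most points}

We next find the side lengths of the torus. This part does not use $N\le8$. We set $a_{N+1}=0$ throughout.

\begin{lem}\label{lem:points}
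For every $\epsilon\in(0,\frac12]$ there are $L=L(N,\kappa,\epsilon)>1$, a Borel set $\Omega\subset M$ with $\meas(\Omega)\ge(1-\epsilon)\meas(M)$, and Borel functions $1\ge a_1(y)\ge\dots\ge a_N(y)>0$ on $\Omega$ with $a_1(y)\ge1/L$, such that for $y\in\Omega$:
\begin{enumerate}
\item $\big|S_r(y)-\log\meas(M)-\sum_i\log\min\{1,r/a_i(y)\}\big|\le L$ for $0<r\le1$.
\item For $1\le k\le N$, the function $\log(r^kp_{r^2}(y,y))$ oscillates by at most $\epsilon$ for $La_{k+1}(y)<r\le a_k(y)$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $\delta\le\delta_1$ and $L_1$ as in Lemma \ref{lem:flat}(3) for $\epsilon/2$, and put $r_*=\min\mathcal R_\delta$. Choose $s$, depending on $M$, so small that $|\log((4\pi r^2)^{N/2}p_{r^2}(y,y))|\le\epsilon/4$ for all $y\in M$ and $r\le L_1s/r_*$.

Start with a ball of radius $1$, which has rank at least $1$ and full measure. Given a ball of rank at least $k$ and radius $R\le s/r_*$, stop. If $R>s/r_*$, apply Lemma \ref{lem:rank} and discard its exceptional set. Cover the rest by flat balls of radius $rR$ with $rR$-separated centers. Apply Lemma \ref{lem:flat} to each of these and discard the exceptional balls. Each remaining ball has radius $s$ or rank at least $n+1>k$, and we repeat the procedure in it.

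The procedure ends after at most $N$ rounds. Each round multiplies the total measure of the balls by at most $C$. So the discarded set has measure at most $C\sqrt\delta\,\meas(M)$, which is at most $\epsilon\,\meas(M)$ for small $\delta$. Let $\Omega$ be its complement.

Each $y\in\Omega$ lies in all the balls of one of finitely many chains. The chain consists of flat balls of dimensions $n_1<\dots<n_l$ and radii $R_1,\dots,R_l$, each followed by a ball of radius $b_j\le R_j$ from Lemma \ref{lem:flat}. We have
\[
R_1\ge r_*,\qquad r_*b_j\le R_{j+1}\le b_j,\qquad s\le b_l\le s/r_* .
\]
With $n_0=0$, put $a_i(y)=R_j$ for $n_{j-1}<i\le n_j$, and $a_i(y)=s$ for $i>n_l$.

By Lemma \ref{lem:flat}(2), $V(y,r)\asymp(r/R_j)^{n_j}V(y,R_j)$ for $r\in[b_j,R_j]$. Together with doubling and the choice of $s$, this proves (1). The range in (2) is empty unless $k=N$ or $k$ is one of the $n_j$. In these cases (2) follows from Lemma \ref{lem:flat}(3) and the choice of $s$, provided $L\ge L_1/r_*$.
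\end{proof}

\begin{prop}\label{prop:profile}
There are $1\ge a_1\ge\dots\ge a_N>0$ with $a_1\ge c$ such that
\begin{equation}\label{eq:profile}
\Big|\fint_MS_r-\log\meas(M)-\sum_i\log\min\{1,r/a_i\}\Big|\le C\qquad(0<r\le1).
\end{equation}
Moreover, for every $\epsilon>0$ there is $L=L(N,\kappa,\epsilon)$ with the following property. For each $1\le k\le N$ and all $y$ outside a set of measure at most $\epsilon\,\meas(M)$, the function $\log(r^kp_{r^2}(y,y))$ oscillates by at most $\epsilon$ for $La_{k+1}<r\le a_k/L$.
\end{prop}

\begin{proof}
Apply Lemma \ref{lem:points} with $\epsilon=\frac12$, and let $a_i$ be the smallest median of $a_i(y)$ on $\Omega$. These numbers are ordered. As a function of $\log r$, the sum in Lemma \ref{lem:points}(1) has slope $\sharp\{i\mid a_i(y)>r\}$.

For $r\in(a_{k+1},a_k)$ this slope is at least $k$ on the set $\{a_k(y)\ge a_k\}$, and at most $k$ on the set $\{a_{k+1}(y)\le a_{k+1}\}$. Both sets have measure at least $\meas(M)/4$. By Lemma \ref{lem:bmo}, the mean of $S_r$ on either of them is within $C$ of $\fint_MS_r$. Therefore
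\begin{equation}\label{eq:increment}
\Big|\fint_M(S_r-S_{r'})-k\log(r/r')\Big|\le C\qquad\text{for positive }r,r'\in[a_{k+1},a_k].
\end{equation}
Since $|S_r-\log\meas(M)|\le C$ for $a_1\le r\le1$, this proves \eqref{eq:profile}.

For the second statement apply Lemma \ref{lem:points} again, now with $\epsilon/3$. Let $C'$ denote constants depending also on $\epsilon$, and let $D$ be large. We may assume $a_k\ge Da_{k+1}$, since otherwise the range is empty for $L\ge D$. By \eqref{eq:increment}, Lemma \ref{lem:bmo} and Chebyshev's inequality,
\[
S_{a_k}(y)-S_{a_k/D}(y)\ge k\log D-C'
\]
outside a set of measure $\epsilon\,\meas(M)/3$. If $a_k(y)<a_k/D$, then the left side is at most $(k-1)\log D+C'$ by Lemma \ref{lem:points}(1). So for large $D$ we have $a_k(y)\ge a_k/D$ outside that set. In the same way $a_{k+1}(y)\le Da_{k+1}$ outside another such set. Now apply Lemma \ref{lem:points}(2).
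\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Let $N\le8$. Then $\gamma=26/25$ satisfies $7\gamma^2<8(2-\gamma)$, so $1<\gamma<\gamma_N$. Theorem \ref{thm:RH}, Jensen's inequality and \eqref{eq:profile} give
\begin{equation}\label{eq:trace}
Z(r^2)\asymp\meas(M)\exp\Big(-\fint_MS_r\Big)\asymp\prod_i\max\{1,a_i/r\}\qquad(0<r\le1).
\end{equation}
With H\"older's inequality they also give, for every Borel set $A$,
\begin{equation}\label{eq:nonconc}
\int_Ap_t(x,x)\le C\Big(\frac{\meas(A)}{\meas(M)}\Big)^{1/26}Z(t)\qquad(0<t\le1).
\end{equation}

We adjust the $a_i$ by bounded factors. Put $v_0=1$, $v_N=\meas(M)$, and
\[
v_k=(4\pi t_k)^{k/2}Z(t_k),\qquad t_k=a_ka_{k+1},\qquad(1\le k<N).
\]
Note that $v_N=\lim_{t\to0}(4\pi t)^{N/2}Z(t)$. By \eqref{eq:trace}, $v_k\asymp a_1\cdots a_k$ for all $k$. Let $T$ be the rectangular torus with side lengths $v_k/v_{k-1}\asymp a_k$. Its volume is $\meas(M)$. It is enough to prove (2) with the windows defined by the $a_k$.

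(1) By \eqref{eq:count} and \eqref{eq:trace}, both $\cN_M(\lambda)$ and $\cN_T(\lambda)$ are comparable to $\Phi(\lambda)=\prod_i\max\{1,a_i\sqrt\lambda\}$ for all $\lambda>0$. Both equal $1$ for $\lambda<c$. For $\lambda\ge c$ and $D\ge1$ we have $\Phi(D\lambda)\ge c\sqrt D\,\Phi(\lambda)$, because $a_1\ge c$. Hence $\cN_M(\lambda)\le\cN_T(C\lambda)$ and $\cN_T(\lambda)\le\cN_M(C\lambda)$ for all $\lambda$. This is (1).

(2) If $a_1\sqrt\lambda$ is small, both counting functions equal $1$. It remains to consider a sequence of pairs $(M,\lambda)$ such that, for a fixed $k\ge1$,
\[
a_k\sqrt\lambda\to\infty,\qquad a_{k+1}\sqrt\lambda\to0 .
\]
By the second part of Proposition \ref{prop:profile} and by \eqref{eq:nonconc}, for small $\epsilon$ the function $\log(r^kZ(r^2))$ oscillates by at most $C\epsilon^{1/26}$ on the range $La_{k+1}<r\le a_k/L$. For fixed $t>0$, this range eventually contains $\sqrt{t/\lambda}$. It also contains $\sqrt{t_k}$ if $k<N$, and all small $r$ if $k=N$. Therefore
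\[
\frac{Z(t/\lambda)}{v_k\lambda^{k/2}}\to(4\pi t)^{-k/2}\qquad\text{for every }t>0 .
\]
The left side is the Laplace transform of the measure $(v_k\lambda^{k/2})^{-1}\sum_j\delta_{\lambda_j/\lambda}$. The continuity theorem for Laplace transforms \cite[XIII.1]{Feller} gives
\[
\frac{\cN_M(\lambda)}{v_k\lambda^{k/2}}\to\frac{\omega_k}{(2\pi)^k}.
\]
The first $k$ side lengths of $T$ have product $v_k$, so counting lattice points gives the same limit for $\cN_T(\lambda)$. This proves (2). \qed

\section{Dimension nine, limit spaces and eigenfunctions}\label{sec:nine}

\subsection{Proof of Theorem \ref{thm:nine}}

The examples are doubly warped products of the type used in \cite{PW,DHPW}, with an expanding $2$-sphere in place of the circle. Put $d=N-3\ge6$ and consider
\[
g=dr^2+f(r)^2g_{\mathbb S^2}+\epsilon^2h(r)^2g_{\mathbb S^d},\qquad r\in[r_-,r_+].
\]
The eigenvalues of its Ricci tensor are
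\begin{gather*}
\Ric_r=-2\frac{f''}f-d\frac{h''}h,\qquad
\Ric_{\mathbb S^2}=-\frac{f''}f+\frac{1-f'^2}{f^2}-d\frac{f'h'}{fh},\\
\Ric_{\mathbb S^d}=-\frac{h''}h+(d-1)\frac{\epsilon^{-2}-h'^2}{h^2}-2\frac{f'h'}{fh}.
\end{gather*}
For small $\delta>0$, let $h=r^{1/2}$ on $[\delta/2,2]$ and $f=r^{-1/2}$ on $[\delta,1]$. Extend these functions smoothly as follows.
\begin{itemize}
\item On $[\delta/2,\delta]$ let $f'/f=-\chi/(2r)$. Here $\chi$ is nondecreasing, vanishes near $\delta/2$, and equals $1$ near $\delta$. Put $\chi=1$ on $[\delta,1]$.
\item For $r\le\delta/2$ let $f$ be constant. Let $h$ be concave, and linear near the point $r_-\ge-\delta/2$ where it vanishes. Put $\epsilon=1/h'(r_-)\le\sqrt{2\delta}$.
\item On $[1,2]$ let $f''=3\tilde\chi f/(4r^2)$, where $0\le\tilde\chi\le1$ equals $1$ near $1$ and $0$ near $2$. By convexity $f'\ge-\frac12$ and $f\ge\frac12$ there. By Riccati comparison $f'/f\le-1/(2r)$.
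\item For $r\ge2$ let $f$ be concave, with slope $-1$ near the point $r_+$ where it vanishes. Let $h$ be concave and nondecreasing, and constant near $r_+$.
\end{itemize}
The last two steps do not depend on $\delta$. The result is a smooth metric on $M=\mathbb S^N$ whose diameter is comparable to $1$.

Everywhere $f'\le0$, $h''\le0$ and $0\le\epsilon h'\le1$, so $\Ric_{\mathbb S^d}\ge0$. Outside $[\delta/2,2]$ we also have $f''\le0$ and $|f'|\le1$, so $\Ric\ge0$ there. On $[\delta/2,2]$ we have $f''/f\le3/(4r^2)$, and hence
\[
\Ric_r\ge\frac{d-6}{4r^2}\ge0 .
\]
On $[\delta/2,1]$ we have $f''/f\le3\chi/(4r^2)$, so $\Ric_{\mathbb S^2}\ge(d-4)\chi/(4r^2)$. On $[1,2]$ we have $\Ric_{\mathbb S^2}\ge(d-3)/(4r^2)$. Thus $\Ric\ge0$.

Let $\sqrt{2\delta}\le s\le\rho\le1$. The shell $\{\rho\le r\le2\rho\}$ is uniformly bi-Lipschitz to the product of an interval of length $\rho$, a $2$-sphere of radius $\rho^{-1/2}$, and a sphere of radius at most $s$. So it is covered by $Cs^{-3}$ balls of radius $s$. The same bound holds for $\{r\ge1\}$, and also for $\{r\le s\}$, which lies within distance $2s$ of $\{r=s\}$. By \eqref{eq:gauss}, the integral of $p_{s^2}(x,x)$ over any ball of radius $s$ is at most $C$.

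In the other direction, if $4s\le r(x)\le1$, then $V(x,s)\le Cs^3(\epsilon h(r(x)))^d$. So $Z(s^2)\ge cs^{-3}\int_{4s}^1f^2\,dr$ for $s\le\frac14$. Altogether, for $\sqrt{2\delta}\le s\le\rho\le1$,
\begin{equation}\label{eq:log}
Z(s^2)\asymp s^{-3}\log(e/s),\qquad\int_{\{r\ge\rho\}}p_{s^2}(x,x)\le Cs^{-3}\log(e/\rho).
\end{equation}

Suppose that for every small $\delta$ the spectrum is comparable, with one fixed constant, to that of a flat $N$-torus. By reduction of lattices, a flat torus is $C(N)$-bi-Lipschitz to a rectangular one. So $Z(s^2)$ is comparable to $\prod_i\max\{1,a_i/s\}$ for some $a_i$, uniformly in $\delta$.

Put $t=\log(1/s)$ and $t_\delta=\log(1/\sqrt{2\delta})$. By \eqref{eq:log} there is a convex piecewise linear function $\Psi$ with integer slopes such that $\Psi(t)=\log(1+t)+O(1)$ on $[0,t_\delta]$. If the right slope of $\Psi$ at $t_\delta/2$ is at most $0$, then $\Psi(t_\delta/2)\le\Psi(0)$. Otherwise the slope is at least $1$, and $\Psi(t_\delta)\ge\Psi(t_\delta/2)+t_\delta/2$. Both are impossible as $\delta\to0$. \qed

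\subsection{Proof of Corollary \ref{cor:limit}}

Rescale so that the approximating manifolds have diameter $1$, and normalize their measures to be probability measures. After passing to a subsequence their numbers $a_i$ converge. Let $k\ge1$ be the number of positive limits.

The functions $V(\cdot,r)$ converge uniformly. So \eqref{eq:gauss}, \eqref{eq:trace} and Theorem \ref{thm:RH} show that, for small $r$, the functions $r^k/\meas(B_r(x))$ on $X$ are bounded in $L^{26/25}$ and have integrals bounded away from $0$. In particular they are uniformly integrable.

On the other hand, $r^n/\meas(B_r(x))$ has a finite positive limit almost everywhere \cite[Theorem 4.1]{AHT}. Fatou's lemma excludes $k<n$, and uniform integrability excludes $k>n$. So $k=n$, and \eqref{eq:AHT} holds by Vitali's convergence theorem. This implies the regular Weyl's law \cite[Theorem 4.3]{AHT} and $\mathcal H^n(X)<\infty$ \cite[\S5.2]{DHPW}. \qed

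\subsection{Proof of Corollary \ref{cor:ding}}

Assume $\diam M=1$ and put $t=\min\{1,1/\lambda\}$. Then $\sum_{\lambda_j\le\lambda}f_j(x)^2\le e\,p_t(x,x)$. So \eqref{eq:ding} follows from \eqref{eq:nonconc} and \eqref{eq:count}.

For $N\ge9$ take the examples above, with $A=\{r<\rho\}$ and $\lambda=1/(2\delta)$. For $\sqrt{2\delta}\le\rho$, the relative volume of $A$ is at most $C\rho^{d/2}$. By \eqref{eq:count} and \eqref{eq:log},
\[
\frac1{\cN_M(\lambda)}\sum_{\lambda_j\le\lambda}\int_{M\setminus A}f_j^2\le C\,\frac{\log(e/\rho)}{\log(1/\delta)} .
\]
Choose first $\rho$ and then $\delta$ small. \qed

\end{document}
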